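\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[british]{babel}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{definition}[theo]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\ch}{ch}
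\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Stability and holonomy of instanton bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An instanton bundle on $\bP^{2n+1}$ is a holomorphic vector bundle of rank $2n$ given by a monad of ADHM type. We prove that every instanton bundle is slope stable, in all dimensions and for all quantum numbers. We then show that the holonomy group of its Hermitian-Einstein connection is $\Sp_n$ if the bundle is symplectic and $\SU_{2n}$ otherwise. The proof of stability encodes holomorphic tensors of low order by unique prepotentials, which Hartogs' Theorem forces to be constant.
\end{abstract}

\maketitle

\section{Introduction}

The twistor correspondence turns instantons on the four-sphere into holomorphic vector bundles on $\bP^3$. Atiyah, Drinfeld, Hitchin and Manin \cite{ADHM} showed that these bundles arise from three-term complexes of matrices of linear forms, called monads. Salamon \cite{Sa} and Corrigan, Goddard and Kent \cite{CGK} extended the construction to gauge fields in dimension $4n$, where the twistor space is $\bP^{2n+1}$. Okonek and Spindler \cite{OS} then dropped the reality conditions and began the study of the resulting rank $2n$ bundles, the {\it (mathematical) instanton bundles}, and of their moduli.

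A basic question about these bundles is whether they are stable. For $n=1$ this holds because they have no sections. Those coming from unitary gauge fields on $\bH P^n$ carry Hermitian-Einstein metrics \cite{MS,Ni}, but a complex monad comes with no such metric. In 1994 Ancona and Ottaviani \cite{AO} proved that all instanton bundles are simple and that all those on $\bP^5$ are stable. In every dimension they also proved stability for the special symplectic bundles of Spindler and Trautmann \cite{ST}, and hence for their general deformations. Semistability is known in general, by a theorem of Jardim \cite{Ja}. To our knowledge, the stability of an arbitrary instanton bundle has remained open for every $n\geq 3$.

The usual tool for such questions is Hoppe's criterion \cite{Hop}, by which a bundle $E$ with $c_1=0$ is stable if its proper exterior powers have no sections. It cannot apply to a symplectic bundle of rank at least four, whose even exterior powers do have sections. One has to use the fact that a destabilising subsheaf gives a section of $\Lambda^rE$ which is {\it decomposable} at every point. This is a nonlinear condition.

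We deal with it by a method that has a parallel in the work of Devchand, Pontecorvo and Spiro on instantons over hyperk\"ahler manifolds \cite{DPS}, which has its roots in the harmonic space method \cite{GIOS,ACD}. They lift an instanton to a principal bundle over the twistor space and replace it with a holomorphic function, the {\it prepotential}, subject only to a homogeneity equation. Classical function theory can then be applied. They use Montel's Theorem and point to Hartogs' Theorem as a further tool. Here we attach prepotentials to tensors instead of connections. On $\bP^N$, a holomorphic tensor of order less than $N$ has a prepotential, and this is constant by Hartogs' Theorem. Prepotentials are unique up to order $N$. Hence a quadratic identity satisfied by a tensor of order at most $N/2$ is also satisfied by its prepotential. Applied to the Pl\"ucker relations, this shows that a destabilising subsheaf of rank at most $N/2$ is generically spanned by global sections. By duality no other ranks need to be considered, and so {\it every instanton bundle on $\bP^{2n+1}$ is stable} (Theorem \ref{stability}).

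A stable bundle has a Hermitian-Einstein connection, whose holonomy group governs the stability of all associated bundles (see \cite{BK} for the algebraic theory). Our second result is that {\it the holonomy group of an instanton bundle is $\Sp_n$ if the bundle is symplectic and $\SU_{2n}$ otherwise} (Theorem \ref{holonomy}). For instance, all its symmetric powers are stable. Returning to gauge theory, we deduce that {\it the corresponding complex instanton has Zariski dense holonomy in $\Sp_n(\bC)$ or $\SL_{2n}(\bC)$ on every ball of $\bH^n$ on which it is defined} (Theorem \ref{local}).

We fix notation and collect known facts in \S 2. Prepotentials are introduced in \S 3, which contains the main new step, Proposition \ref{decomposable}. The three theorems are proved in \S 4.

\section{Preliminaries}

\subsection{Monads and instanton bundles}
Let $V$ be a complex vector space of dimension $N+1\geq 3$ and $\bP^N$ the space of its lines. We denote the hyperplane class by $h$ and identify first Chern classes with integers. By a {\it monad} we shall always mean a complex
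\begin{equation}\label{monad}
A\otimes\cO(-1)\overset{\alpha}{\longrightarrow}W\otimes\cO\overset{\beta}{\longrightarrow}C\otimes\cO(1)\ ,
\end{equation}
where $A$, $W$, $C$ are vector spaces, $\dim A=\dim C=k\geq1$, and $\alpha$ is injective and $\beta$ surjective at every point. Its {\it cohomology} $E=\ker\beta/\operatorname{im}\alpha$ is a vector bundle with
\begin{equation}\label{chern}
\ch(E)=\dim W-k(e^h+e^{-h})\ .
\end{equation}
In particular $c_1(E)=0$. The dual bundle $E^*$ is the cohomology of the dual monad. Setting $K=\ker\beta$ and $T=\operatorname{coker}\alpha$, we have exact sequences of vector bundles
\begin{align}
\label{seqT}&0\to A\otimes\cO(-1)\to W\otimes\cO\to T\to0\ ,\\
\label{seqE}&0\to E\to T\to C\otimes\cO(1)\to0\ ,\\
\label{seqK}&0\to A\otimes\cO(-1)\to K\to E\to0\ .
\end{align}

\begin{definition}
An {\it instanton bundle} with quantum number $k$ is the cohomology of a monad \eqref{monad} with $N=2n+1$ and $\dim W=2n+2k$. It is {\it symplectic} if it has a nondegenerate holomorphic skew-symmetric form.
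\end{definition}

Instanton bundles are often required, in addition, to be trivial on some line or to be symplectic. We impose neither condition, so our results cover these narrower definitions as well.

\subsection{Stability, Hermitian-Einstein connections and holonomy}\label{HE}
A bundle $E$ on $\bP^N$ with $c_1(E)=0$ is {\it stable} if $c_1(F)<0$ for every coherent subsheaf $F$ with $0<\rk F<\rk E$. It suffices to test saturated subsheaves, that is, those for which $E/F$ is torsion free. A Hermitian metric on $E$ is {\it Hermitian-Einstein} if the curvature of its Chern connection has zero contraction with the Fubini-Study form. Every stable bundle has such a metric \cite{UY}. A Hermitian-Einstein bundle $M$ with $c_1(M)=0$ has the following properties \cite[Chapters III--V]{Ko}:
\begin{itemize}
\item[a)] its holomorphic sections are precisely its parallel sections;
\item[b)] it is a direct sum of parallel subbundles, each stable with $c_1=0$;
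\item[c)] $\ch_2(M)=a\,h^2$ with $a\leq0$, and $a=0$ only if $M$ is flat.
\end{itemize}

Suppose that $E$ is stable, of rank at least two, and fix a fibre $E_o$. Since $\bP^N$ is simply connected and $\det E$ is flat, the holonomy group $G^o$ of the Hermitian-Einstein connection is a connected Lie subgroup of $\SU(E_o)$. It acts irreducibly, since $E$ is indecomposable. By Schur's Lemma its Lie algebra has no centre, so $G^o$ is semisimple and compact. Each unitary representation $R$ of $G^o$ determines an associated Hermitian-Einstein bundle $E_R$ with $c_1=0$. By (a) and (b), the sections of $E_R$ correspond to the invariant vectors of $R$, and $E_R$ is stable whenever $R$ is irreducible.

We write $\Sp_n\subset\SU_{2n}$ for the compact symplectic group and $\fsp_n$ for the Lie algebra of its complexification $\Sp_n(\bC)$.

\subsection{Two vanishing lemmas}
We call a bundle {\it acyclic} if all its cohomology groups, including $H^0$, vanish. Thus $\cO(j)$ is acyclic for $-N\leq j\leq-1$.

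\begin{lem}\label{acyclic}
Let $E$ be the cohomology of a monad and $M$ a direct summand of a tensor product of at most $d$ factors, each equal to $E$ or $E^*$. Then $M(-t)$ is acyclic for $d<t\leq N-d$.
\end{lem}

\begin{proof}
The tensor product of the corresponding monads is a bounded complex whose only cohomology sheaf is the given tensor product. Its terms are sums of bundles $\cO(j)$ with $|j|\leq d$. After the twist they are all acyclic.
\end{proof}

The next lemma is not new. In the symplectic case the determinant of $b_n$ is the invariant of Costa and Ottaviani \cite{CO}, and complementary exterior powers are compared in a similar way in \cite{KPR}.

\begin{lem}\label{injective}
For the monad of an instanton bundle on $\bP^{2n+1}$, the maps
$$b_j\colon W\otimes S^jC\to V^*\otimes S^{j+1}C\ ,\qquad b_j(w\otimes f)(x)=(\beta(x)w)\cdot f\ ,$$
are injective for $0\leq j\leq n$.
\end{lem}

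\begin{proof}
Multiplication by a nonzero element of $S^{n-j}C$ embeds $\ker b_j$ in $\ker b_n$, so we may take $j=n$. The surjection $\beta$ gives the exact Koszul sequence
$$0\to(\Lambda^{n+1}K)(-n)\to P^0\to P^1\to\dots\to P^{n+1}\to0\ ,$$
where $P^i=\Lambda^{n+1-i}W\otimes S^iC\otimes\cO(i-n)$. The bundles $P^i$ with $i<n$ are acyclic, while $P^n$ and $P^{n+1}$ have no higher cohomology. Hence
$$\ker b_n\simeq H^n\big((\Lambda^{n+1}K)(-n)\big)\ .$$
By \eqref{seqK}, the bundle $(\Lambda^{n+1}K)(-n)$ has a filtration with quotients
$$\Lambda^iA\otimes(\Lambda^{n+1-i}E)(-n-i)\ ,\qquad0\leq i\leq n+1\ .$$
For $i\geq1$ these are acyclic by Lemma \ref{acyclic}, with $d=n+1-i$ and $t=n+i$. For $i=0$ we use $\Lambda^{n+1}E\simeq\Lambda^{n-1}E^*$ and apply the same lemma with $d=n-1$ and $t=n$. Thus $\ker b_n=0$.
\end{proof}

\section{Holomorphic tensors and prepotentials}

\subsection{Functions of given charge}
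Consider the principal $\bC^*$-bundle $V\setminus\{0\}\to\bP^N$ and let $H_0$ be its Euler vector field. When $V=\bH^{n+1}$, the part of this bundle lying over $\bH^n\subset\bH P^n$ sits between the harmonic space and the twistor space of $\bH^n$ (see \cite[Remark 3.1]{DPS}). A holomorphic function $f$ on $V\setminus\{0\}$ has {\it charge} $j$ if $H_0{\cdot}f=jf$. Such functions are the sections of $\cO(j)$.

Fix a monad \eqref{monad}. We regard tensors of $E$ as tensors of the larger bundle $T$, by means of \eqref{seqE}. For $x\in V\setminus\{0\}$, let $\pi_x\colon W\to T_{[x]}$ be the projection.

\begin{definition}
A {\it prepotential} for a section $s$ of $T^{\otimes m}\otimes\cO(j)$ is a holomorphic map $\xi\colon V\setminus\{0\}\to W^{\otimes m}$ such that
$$H_0{\cdot}\xi=j\,\xi\qquad\text{and}\qquad s(x)=\pi_x^{\otimes m}\,\xi(x)\ \ \text{for all}\ x\ .$$
\end{definition}

Every holomorphic map of charge $j$ is the prepotential of some section. No further equation has to be satisfied.

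\subsection{Existence and uniqueness of prepotentials}
The proof of the following theorem is a standard chase in a resolution, of the kind used for exterior powers in \cite{BS,AO}.

\begin{theo}\label{prepotential}
Let $m\geq1$ and $j\leq0$, and let $s$ be a section of $T^{\otimes m}\otimes\cO(j)$.
\begin{itemize}
\item[1)] If $m<N$, then $s$ has a prepotential.
\item[2)] If $m\leq N$, then $s$ has at most one prepotential.
\item[3)] Any prepotential of $s$ is constant if $j=0$ and zero if $j<0$.
\end{itemize}
\end{theo}

\begin{proof}
The $m$-th tensor power of the resolution \eqref{seqT} is an exact sequence
$$0\to P_m\to\dots\to P_1\to P_0=W^{\otimes m}\otimes\cO\to T^{\otimes m}\to0\ ,$$
in which $P_i$ is a sum of copies of $\cO(-i)$. Let $B_i$ be the image of $P_i$ in $P_{i-1}$ and set $B_{m+1}=0$. The map sending a prepotential to its section is $H^0(P_0(j))\to H^0(T^{\otimes m}\otimes\cO(j))$. Its kernel is $H^0(B_1(j))$ and its cokernel embeds in $H^1(B_1(j))$.

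For $1\leq i\leq m$ the bundle $P_i(j)$ is a sum of negative line bundles, so $H^q(P_i(j))=0$ for $q<N$. The sequence $0\to B_{i+1}\to P_i\to B_i\to0$ therefore gives injections
$$H^q(B_i(j))\hookrightarrow H^{q+1}(B_{i+1}(j))\ ,\qquad q<N\ .$$
If $m<N$, we compose those with $q=i$ and find $H^1(B_1(j))=0$. If $m\leq N$, we compose those with $q=i-1$ and find $H^0(B_1(j))=0$. This proves (1) and (2).

By Hartogs' Theorem a prepotential extends holomorphically across the origin. The charge equation says that its Taylor series contains only terms of degree $j$, and this gives (3).
\end{proof}

The passage from prepotentials to sections commutes with tensor products and with permutations of the factors. By uniqueness, a symmetric or skew-symmetric tensor of order less than $N$ has a prepotential with the same symmetry.

\subsection{Decomposable and symmetric tensors}
We identify $\Lambda^rU$ with the space of skew-symmetric tensors in $U^{\otimes r}$, for any vector space $U$. Let $\Pi$ be the operator on $U^{\otimes2r}$ which skew-symmetrises the first $r+1$ factors. The classical Pl\"ucker relations state that $\eta\in\Lambda^rU$ is decomposable, i.e.\ of the form $u_1\wedge\dots\wedge u_r$, if and only if
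\begin{equation}\label{pluecker}
\Pi(\eta\otimes\eta)=0\ .
\end{equation}
Note that $\Pi$ is a linear combination of permutations which does not depend on $U$.

\begin{prop}\label{decomposable}
Let $F\subset T$ be a coherent subsheaf of rank $r$, with $1\leq r\leq N/2$ and $c_1(F)\geq0$. Then $c_1(F)=0$, and there are vectors $w_1,\dots,w_r\in W$ such that $\pi_xw_1,\dots,\pi_xw_r$ form a basis of the fibre $F_{[x]}$ for general $x$.
\end{prop}

\begin{proof}
Let $c=c_1(F)$. The inclusion of $F$ induces a nonzero map
$$\cO(c)=(\Lambda^rF)^{**}\longrightarrow\Lambda^rT\ ,$$
that is, a nonzero section $s$ of $\Lambda^rT\otimes\cO(-c)$. On a dense open set $F$ is a subbundle of $T$ and $s(x)$ spans $\Lambda^rF_{[x]}$. Since $r<N$, the section $s$ has a prepotential $\xi\neq0$. By Theorem \ref{prepotential} (3), we have $c=0$ and $\xi$ is a constant element of $\Lambda^rW$.

Now $\Pi(\xi\otimes\xi)$ is a prepotential for the section $\Pi(s\otimes s)$ of $T^{\otimes2r}$. This section is zero, because $s(x)$ is decomposable for general $x$. Since $2r\leq N$, Theorem \ref{prepotential} (2) yields $\Pi(\xi\otimes\xi)=0$. By \eqref{pluecker} we may write $\xi=w_1\wedge\dots\wedge w_r$. So, for general $x$, the line $\Lambda^rF_{[x]}$ is spanned by $\pi_xw_1\wedge\dots\wedge\pi_xw_r$, as required.
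\end{proof}

Prepotentials also give short proofs of two facts that we shall need. The first is classical. The second implies the theorem of Farnik, Frapporti and Marchesi \cite{FFM} that there are no orthogonal instanton bundles, and its proof uses their idea of producing an element of $\ker b_n$.

\begin{prop}\label{nosections}
If $E$ is an instanton bundle, then $H^0(E)=0$ and $H^0(S^2E)=0$.
\end{prop}

\begin{proof}
The prepotential $w\in W$ of a section of $E$ satisfies $\beta(x)w=0$ for all $x$. So $w\in\ker b_0$, which is zero by Lemma \ref{injective}.

Since $N\geq3$, a section of $S^2E$ has a symmetric prepotential $\xi\in W\otimes W$, and $(\beta(x)\otimes\beta(x))\xi=0$ for all $x$. Let $Q(x,y)$ be the image of $(\beta(x)\otimes\beta(y))\xi$ in $S^2C$. This bilinear map is symmetric, because $\xi$ is, and it vanishes for $x=y$. Thus $Q=0$. This means that, for each $y$, the element $(1\otimes\beta(y))\xi$ of $W\otimes C$ lies in $\ker b_1=0$. Hence $\xi\in W\otimes\ker b_0=0$.
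\end{proof}

\section{Stability and holonomy theorems}

\subsection{The stability theorem}

\begin{theo}[Stability Theorem]\label{stability}
Every instanton bundle on $\bP^{2n+1}$ is stable. More generally, the cohomology $E$ of a monad \eqref{monad} on $\bP^N$ is stable whenever $\rk E\leq2\lfloor N/2\rfloor+1$ and $H^0(E)=H^0(E^*)=0$.
\end{theo}

\begin{proof}
The dual of an instanton bundle is again an instanton bundle. So the first claim follows from the second and Proposition \ref{nosections}.

Suppose that $F\subset E$ is saturated, with $0<\rk F<\rk E$ and $c_1(F)\geq0$. The subsheaf $(E/F)^*$ of $E^*$ has the complementary rank and the same first Chern class. One of the two ranks is at most $\lfloor N/2\rfloor$. Passing to the dual monad if necessary, we may assume that $\rk F\leq N/2$.

We apply Proposition \ref{decomposable} to $F\subset E\subset T$. The section $x\mapsto\pi_xw_1$ of $T$ is nonzero. It takes values in the subbundle $E$ at a general point, and hence at every point. This contradicts $H^0(E)=0$.
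\end{proof}

\begin{rem}
The second claim holds, with the same proof, on any smooth projective variety of dimension $N\geq2$ whose Picard group is generated by an ample bundle $\cO(1)$. Prepotentials are then sections of $W^{\otimes m}\otimes\cO(j)$, and the vanishing needed in Theorem \ref{prepotential} is Kodaira's.
\end{rem}

\subsection{A bound for the weights of the holonomy group}
From now on $E$ is an instanton bundle and $N=2n+1$. By Theorem \ref{stability}, it has a holonomy group $G^o\subset\SU(E_o)$ as in \S\ref{HE}. Let $G$ be the complexification of $G^o$, with Lie algebra $\fg$ and Cartan subalgebra $\ft$.

The Chern-Weil homomorphism maps the algebra of Weyl-invariant polynomials on $\ft$ to $\bC[h]/(h^{N+1})$. This algebra is freely generated by homogeneous polynomials $f_i$, whose images we write as $a_ih^{\deg f_i}$, with $a_i=0$ if $\deg f_i>N$. The map $(f_i)\colon\ft\to\bC^{\dim\ft}$ is surjective, so we may fix $z\in\ft$ with $f_i(z)=a_i$ for all $i$. For every representation $R$ of $G^o$ we then have
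\begin{equation}\label{roots}
\ch(E_R)=\sum_\mu e^{\mu(z)h}\mod h^{N+1}\ ,
\end{equation}
where $\mu$ runs through the weights of $R$, with multiplicities. For the weights of $E_o$, comparison with \eqref{chern} gives
\begin{equation}\label{powers}
\sum_\mu\mu(z)^2=\sum_\mu\mu(z)^4=-2k\qquad\text{if}\ n\geq2\ .
\end{equation}

Let $X$ be a finite family of weights, repetitions being allowed. We say that $X$ has {\it order at most $d$} if $\sum_{\mu\in X}e^\mu$ is an integer linear combination of characters of submodules of tensor products of at most $d$ factors $E_o$ or $E_o^*$. Such a family is Weyl-invariant. For example, the weights of any ideal of $\fg\subset E_o\otimes E_o^*$ have order at most $2$.

\begin{prop}\label{count}
If $X$ has order at most $d$ and contains exactly $\nu>0$ distinct nonzero weights, then
\begin{equation}\label{bound}
\nu+2d\geq2n+2\ .
\end{equation}
\end{prop}

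\begin{proof}
Assume instead that $\nu+2d\leq N$. The Hilbert polynomial identifies the rational Grothendieck group of $\bP^N$ with the space of rational polynomials of degree at most $N$. Hence the $N-2d$ conditions
$$\chi(M(-t))=0\ ,\qquad d<t\leq N-d\ ,$$
define a subspace of dimension $2d+1$. This subspace contains the independent classes $\cO(j)$, $|j|\leq d$, and so it is spanned by them. By Lemma \ref{acyclic}, it also contains the class of $E_R$ for each of the submodules $R$ in the definition of order. From \eqref{roots} we obtain rational numbers $q_j$ such that
$$\sum_{\mu\in X}\mu(z)^p=\sum_{j=-d}^dq_j\,j^p\ ,\qquad0\leq p\leq N\ .$$
There are at most $\nu+2d+1\leq N+1$ distinct numbers among the $\mu(z)$ and the integers $-d,\dots,d$. As the Vandermonde matrix is invertible, each of them has the same total coefficient on both sides. A number $\mu(z)$ has a positive coefficient on the left, so it must be an integer.

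The real span of $X$ is nonzero and Weyl-invariant. It therefore contains all roots of some simple ideal $\fg_1$ of $\fg$, and these roots are real on $z$. By \eqref{roots}, $\ch_2(E_{\fg_1})$ is a non-negative multiple of $h^2$. By \S\ref{HE} (c), the bundle $E_{\fg_1}$ is flat. Since $\bP^N$ is simply connected, $G^o$ acts trivially on $\fg_1$, which is absurd.
\end{proof}

\subsection{The holonomy theorem}
We use the classification of the nontrivial irreducible representations of complex simple Lie algebras whose weight spaces are all one-dimensional \cite[Theorem 4.6.3]{How}. Up to duality and isomorphisms of Lie algebras, they are:
\begin{itemize}
\item[--] the representations $\Lambda^p\bC^m$ and $S^p\bC^m$ of $\fsl_m$;
\item[--] the vector, spin and half-spin representations of $\fso_m$;
\item[--] the standard representation of $\fsp_m$ and the $14$-dimensional representation $\Lambda^3_0\bC^6$ of $\fsp_3$;
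\item[--] the representations of dimensions $7$, $27$ and $56$ of the algebras of types $G_2$, $E_6$ and $E_7$, respectively.
\end{itemize}

\begin{theo}[Holonomy Theorem]\label{holonomy}
The holonomy group of the Hermitian-Einstein connection of an instanton bundle $E$ on $\bP^{2n+1}$ is $\Sp_n$ if $E$ is symplectic and $\SU_{2n}$ otherwise.
\end{theo}

\begin{proof}
For $n=1$ the only possibility is $G^o=\SU_2=\Sp_1$, so let $n\geq2$. By Proposition \ref{nosections}, the module $E_o$ is not orthogonal, i.e.\ it has no invariant nondegenerate symmetric form. Applying \eqref{bound} to the weights of $E_o$, with $d=1$, we see that $E_o$ has $2n$ distinct weights. Its weight spaces are therefore one-dimensional.

We claim that $\fg$ is simple. Otherwise $E_o$ is a tensor product of at least two nontrivial irreducible modules, one for each simple ideal. Let $r\geq2$ be the least of their dimensions and $\fg_1$ the corresponding ideal, so that $r^2\leq2n$. Each root of $\fg_1$ is a difference of two weights of this module, so there are at most $r^2-r$ roots. Then \eqref{bound}, with $d=2$, gives
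$$r^2-r+4\geq2n+2\geq r^2+2\ .$$
Hence $r=2$ and $E_o=\bC^2\otimes\bC^2$. This module is orthogonal, and the claim follows.

Thus $(\fg,E_o)$ is in the above list. We now exclude all entries except the standard representations of $\fsl_{2n}$ and $\fsp_n$. Each argument applies equally to the dual module.

\smallskip
(1) {\it Orthogonal modules.} These include the vector representations of $\fso_m$, the spin representation of $\fso_7$, the half-spin representations of $\fso_8$ and the representation $\Lambda^2\bC^4$ of $\fsl_4$. None of them can occur.

\smallskip
(2) {\it The algebras $\fsl_2$, $\fsl_3$, $G_2$, $E_6$ and $E_7$.} For these, every invariant polynomial of degree four is a multiple of the square of the quadratic one. So the weights of $E_o$ satisfy an identity $\sum\mu^4=c\,(\sum\mu^2)^2$ on $\ft$. Evaluation at a nonzero element on which the weights are real shows that $c>0$. But then \eqref{powers} gives $-2k=4ck^2$, which is impossible.

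\smallskip
(3) {\it The modules $\Lambda^p\bC^m$ and $S^p\bC^m$, with $m\geq4$ and $p\geq2$.} For exterior powers we may assume that $p\leq m/2$ and, by (1), that $m\geq5$. Let $\varepsilon_1,\dots,\varepsilon_m$ be the weights of $\bC^m$. For $0\leq j<\min(p,m)$, let $R_j$ be the irreducible module with Young diagram $(p-j,1^j)$. The expansion of a power sum in Schur functions reads
$$\sum_{i=1}^me^{p\varepsilon_i}=\sum_j(-1)^j\operatorname{char}R_j\ .$$
By Pieri's rule, $R_j\otimes\bC^m$ and $R_{j+1}\otimes\bC^m$ have the common summand with diagram $(p-j,1^{j+1})$. Since $R_j\not\simeq R_{j+1}$, each of these two modules occurs in the tensor product of the other with $\fg$. Now $E_o$ is the first or the last of the $R_j$, and there are at most $p$ of them. Hence the family $(p\varepsilon_i)$ has order at most $2p-1$, and \eqref{bound} gives
$$\dim E_o\leq m+4p-4\ .$$
This fails for $\Lambda^2\bC^m$, since $\binom m2>m+4$ for $m\geq5$. It fails for $\Lambda^p\bC^m$ with $3\leq p\leq m/2$, since then $m\geq6$ and
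$$\binom mp\geq\binom m2>3m-4\geq m+4p-4\ .$$
It fails for $S^p\bC^m$, since $\dim S^p\bC^m-m$ increases with $m$ and $\binom{p+3}3>4p$ for $p\geq2$.

\smallskip
(4) {\it The spin and half-spin modules of $\fso_m$, $m\geq9$, and the module $\Lambda_0^3\bC^6$ of $\fsp_3$.} Let $l$ be the rank of $\fg$ and $U$ its standard representation, which has $2l$ nonzero weights. One of the modules $S^2U$ and $\Lambda^2U$ is $\fg$. The other is the image of $\fg\otimes\fg$ under the anticommutator of matrices. The doubles of the weights of $U$ have character $\operatorname{char}S^2U-\operatorname{char}\Lambda^2U$, so they form a family of order at most $4$. By \eqref{bound},
$$\dim E_o\leq2l+6\ .$$
This excludes $\Lambda_0^3\bC^6$, for which $l=3$. It also excludes the spin modules, of dimension $2^l$, for $l\geq4$, and the half-spin modules, of dimension $2^{l-1}$, for $l\geq6$. There remain the half-spin modules of $\fso_{10}$, with $2n=16$. In this case $U\subset E_o\otimes E_o$, and \eqref{bound} fails with $\nu=10$ and $d=2$.

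\smallskip
The spin module of $\fso_5$ and the half-spin modules of $\fso_6$ are, up to duality, the standard modules of $\fsp_2$ and $\fsl_4$. We conclude that $G^o$ is $\Sp_n$ or $\SU_{2n}$. By \S\ref{HE} (a), the first case occurs exactly when $E$ is symplectic.
\end{proof}

Together with the last remark on associated bundles in \S\ref{HE}, this gives the following

\begin{cor}
Let $E$ be an instanton bundle. Every bundle associated with $E$ by an irreducible representation of $\Sp_n(\bC)$, if $E$ is symplectic, or of $\SL_{2n}(\bC)$, if it is not, is stable. In particular, $S^pE$ is stable for all $p\geq1$. If $E$ is not symplectic, then $\Lambda^pE$, $0<p<2n$, and the bundle of trace-free endomorphisms of $E$ are stable as well.
\end{cor}

\subsection{The local holonomy of complex instantons}
Identify $V$ with $\bH^{n+1}$ and let $\tau\colon\bP^{2n+1}\to\bH P^n$ be the twistor fibration. Let $\cU\subset\bH^n\subset\bH P^n$ be a ball such that $E$ is trivial on every fibre over $\cU$, and set $Z=\tau^{-1}(\cU)$. Such balls exist as soon as $E$ is trivial on one line, because the twistor fibres are Zariski dense among all lines. We do not decide here whether every instanton bundle has this property.

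The twistor correspondence \cite{Sa,MS} provides a complex vector bundle $\cE$ on $\cU$, with fibres $\cE_q=H^0(\tau^{-1}(q),E)$, and a connection $D$ on it, such that $E|_Z$ is $\tau^*\cE$ with the holomorphic structure $(\tau^*D)^{0,1}$. The pair $(\cE,D)$ is a complex instanton in the sense of \cite{DPS}. In general it preserves no Hermitian metric, and its lift is not the Hermitian-Einstein connection.

To compare the two connections we need one more extension theorem of Hartogs type: {\it every meromorphic function on a connected neighbourhood of a line in $\bP^N$ is rational} \cite{Ba,Ro}.

\begin{theo}\label{local}
The holonomy group of $(\cE,D)$ on $\cU$ is Zariski dense in $\Sp_n(\bC)$ if $E$ is symplectic and in $\SL_{2n}(\bC)$ otherwise.
\end{theo}

\begin{proof}
Take the base point $o$ in $Z$ and identify $\cE_{\tau(o)}$ with $E_o$. Let $\Gamma\subset\GL(E_o)$ be the complex Zariski closure of the holonomy group of $D$. By Theorem \ref{holonomy}, it suffices to show that $\Gamma=G$.

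A holomorphic tensor of $E$ is constant along the fibres of $\tau|_Z$, so on $Z$ it is the lift of a tensor $\sigma$ of $\cE$. The form $D\sigma$ has type $(1,0)$ for every complex structure $I$ of the twistor family. Taking $I$ and $-I$, we get $D\sigma=0$. Hence $\Gamma$ fixes the volume form of $E_o$, and the symplectic form if there is one. Thus $\Gamma\subset G$.

By Chevalley's Theorem, $\Gamma$ is the stabiliser in $\GL(E_o)$ of a line $\ell$ in a finite direct sum $R$ of tensor spaces of $E_o$. Parallel transport of $\ell$ by $D$, followed by the lift to $Z$, gives a holomorphic line subbundle $\cL\subset E_R|_Z$, which is trivial on the twistor fibres. In a rational frame of $E_R$, the ratios of the components of a local generator of $\cL$ are meromorphic functions on $Z$, and so they are rational. They define a saturated subsheaf of rank one of $E_R$ on $\bP^N$, that is, a map $\cO(c)\to E_R$ vanishing in codimension at least two. Over $Z$ this is a map of line bundles $\cO(c)\to\cL$ which vanishes on no hypersurface, so it is an isomorphism. Restriction to a twistor fibre shows that $c=0$. Therefore $\ell$ is spanned by the value at $o$ of a global section of $E_R$. This value is fixed by $G^o$, and hence by $G$. Thus $G\subset\Gamma$.
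\end{proof}

\begin{thebibliography}{99}

\bibitem{ACD} D.\,V. Alekseevsky, V. Cort\'es and C. Devchand, {\it Yang-Mills connections over manifolds with Grassmann structure}, J. Math. Phys. {\bf 44} (2003), 6047--6074

\bibitem{AO} V. Ancona and G. Ottaviani, {\it Stability of special instanton bundles on $\bP^{2n+1}$}, Trans. Amer. Math. Soc. {\bf 341} (1994), 677--693

\bibitem{ADHM} M.\,F. Atiyah, V.\,G. Drinfeld, N.\,J. Hitchin and Yu.\,I. Manin, {\it Construction of instantons}, Phys. Lett. A {\bf 65} (1978), 185--187

\bibitem{BK} V. Balaji and J. Koll\'ar, {\it Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. {\bf 44} (2008), 183--211

\bibitem{Ba} W. Barth, {\it Fortsetzung meromorpher Funktionen in Tori und komplex-projektiven R\"aumen}, Invent. Math. {\bf 5} (1968), 42--62

\bibitem{BS} G. Bohnhorst and H. Spindler, {\it The stability of certain vector bundles on $\bP^n$}, in ``Complex algebraic varieties (Bayreuth, 1990)'', Lecture Notes in Math. 1507, pp. 39--50, {\it Springer, Berlin}, 1992

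\bibitem{CGK} E. Corrigan, P. Goddard and A. Kent, {\it Some comments on the ADHM construction in $4k$ dimensions}, Comm. Math. Phys. {\bf 100} (1985), 1--13

\bibitem{CO} L. Costa and G. Ottaviani, {\it Nondegenerate multidimensional matrices and instanton bundles}, Trans. Amer. Math. Soc. {\bf 355} (2003), 49--55

\bibitem{DPS} C. Devchand, M. Pontecorvo and A. Spiro, {\it Instantons on hyperk\"ahler manifolds}, arXiv preprint, December 2018

\bibitem{FFM} {\L}. Farnik, D. Frapporti and S. Marchesi, {\it On the non-existence of orthogonal instanton bundles on $\bP^{2n+1}$}, Matematiche (Catania) {\bf 64} (2009), 81--90

\bibitem{GIOS} A. Galperin, E. Ivanov, V. Ogievetsky and E. Sokatchev, {\it Gauge field geometry from complex and harmonic analyticities. I}, Ann. Physics {\bf 185} (1988), 1--21

\bibitem{Hop} H.\,J. Hoppe, {\it Generischer Spaltungstyp und zweite Chernklasse stabiler Vektorraumb\"undel vom Rang $4$ auf $\bP_4$}, Math. Z. {\bf 187} (1984), 345--360

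\bibitem{How} R. Howe, {\it Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, in ``The Schur lectures (1992)'', Israel Math. Conf. Proc. {\bf 8} (1995), 1--182

\bibitem{Ja} M. Jardim, {\it Instanton sheaves on complex projective spaces}, Collect. Math. {\bf 57} (2006), 69--91

\bibitem{Ko} S. Kobayashi, Differential geometry of complex vector bundles, {\it Princeton University Press, Princeton}, 1987

\bibitem{MS} M. Mamone Capria and S.\,M. Salamon, {\it Yang-Mills fields on quaternionic spaces}, Nonlinearity {\bf 1} (1988), 517--530

\bibitem{KPR} N. Mohan Kumar, C. Peterson and A.\,P. Rao, {\it Monads on projective spaces}, Manuscripta Math. {\bf 112} (2003), 183--189

\bibitem{Ni} T. Nitta, {\it Vector bundles over quaternionic K\"ahler manifolds}, Tohoku Math. J. {\bf 40} (1988), 425--440

\bibitem{OS} C. Okonek and H. Spindler, {\it Mathematical instanton bundles on $\bP^{2n+1}$}, J. Reine Angew. Math. {\bf 364} (1986), 35--50

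\bibitem{Ro} H. Rossi, {\it Continuation of subvarieties of projective varieties}, Amer. J. Math. {\bf 91} (1969), 565--575

\bibitem{Sa} S.\,M. Salamon, {\it Quaternionic structures and twistor spaces}, in ``Global Riemannian geometry (Durham, 1983)'', pp. 65--74, {\it Horwood, Chichester}, 1984

\bibitem{ST} H. Spindler and G. Trautmann, {\it Special instanton bundles on $\bP_{2N+1}$, their geometry and their moduli}, Math. Ann. {\bf 286} (1990), 559--592

\bibitem{UY} K.\,K. Uhlenbeck and S.-T. Yau, {\it On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. {\bf 39} (1986), S257--S293

\end{thebibliography}
\end{document}
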